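\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{\bf Orbital instability of Dirac solitons \\ beyond the massive Thirring model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every solitary wave of the massive Gross--Neveu (Soler) model on the line is
orbitally unstable in $H^s$ for every $s>0$. Arbitrarily small smooth data can reach an
arbitrarily large amplitude, and generic solutions have unbounded Sobolev norms. The same holds
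for all Lorentz and parity invariant cubic Dirac equations other than the massive Thirring model
and the purely pseudoscalar model. The growth is produced by exact, uniformly accelerated
solutions in which a small soliton reflects a wave of negative energy. We construct them by spatial
dynamics in Rindler coordinates, without spectral assumptions.
\end{abstract}

\section{Introduction}

The Hamiltonian of a nonlinear Dirac equation is unbounded in both directions, so the variational
theory \cite{GSS} cannot decide whether its solitary waves are orbitally stable. For the massive
Thirring model (MTM), integrability gives a positive answer \cite{CPS,PS}. We show that the
answer in Sobolev spaces of positive order is negative for the neighbors of this model.

Consider the Cauchy problem for the system
\begin{equation}\label{NLD}
\left\{\begin{array}{l}
i(u_t+u_x)+v+\alpha|v|^2u+\beta v^2\bar u=0,\\
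i(v_t-v_x)+u+\alpha|u|^2v+\beta u^2\bar v=0,
\end{array}\right.\qquad \alpha,\beta\in\R .
\end{equation}
Its nonlinearity is generated by $W=\alpha|u|^2|v|^2+\beta\,{\rm Re}(\bar u^2v^2)$, the most general
real quartic polynomial invariant under the gauge, Lorentz, and parity transformations. The MTM is the
case $\beta=0$. The massive Gross--Neveu model, or one-dimensional cubic Soler model, is the case
$\alpha=\beta$. The purely pseudoscalar model $\alpha+\beta=0$ is not treated here.
We use the following known result (see \cite{Huh}, and \cite{ZZ} for the $L^2$ theory).

\begin{thm}\label{thm-gwp}
Let $m\geq1$ be an integer. For $(u_0,v_0)\in H^m(\R)$, system \eqref{NLD} has a unique solution in
$C(\R;H^m(\R))$. It depends continuously on the data and conserves the charge
$Q=\|u\|_{L^2}^2+\|v\|_{L^2}^2$. Its values in the triangle $\{x_1+t\leq x\leq x_2-t,\ t\geq0\}$ are
determined by the data on $[x_1,x_2]$.
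\end{thm}

Huh's argument covers all real $\alpha,\beta$. Indeed, the identity
$(|u|^2+|v|^2)_t+(|u|^2-|v|^2)_x=0$ gives $\int_0^t|v(x+t',t')|^2dt'\leq Q/2$ for $t>0$. Integration along
characteristics then gives $|u|\leq e^{|\beta|Q/2}(\|u_0\|_{L^\infty}+\sqrt{tQ/2})$, and likewise for $v$.
The rest is the local theory of semilinear hyperbolic systems.

A \emph{solitary wave} is a nonzero solution $e^{-i\omega t}(U(x),V(x))$ with $(U,V)\in H^1(\R)$ and
$\omega\in\R$. Its \emph{orbit} $\mathcal O$ consists of the Cauchy data of all its images under gauge
transformations, translations, and Lorentz boosts. Our main result is the following theorem.

\begin{thm}\label{thm-main}
Assume that $\beta\neq0$ and $\alpha+\beta\neq0$. Let $m\geq1$ be an integer, $2<p\leq\infty$, and
$(u_*,v_*)\in H^m(\R)$. For every $\epsilon>0$, there are $(u_0,v_0)\in C_c^\infty(\R)$ and $T>0$ such that
\begin{equation}\label{before}
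\|u_0-u_*\|_{H^m}+\|v_0-v_*\|_{H^m}\leq\epsilon,
\end{equation}
whereas the solution of \eqref{NLD} with the data $(u_0,v_0)$ satisfies
\begin{equation}\label{after}
\min\{\|u(\cdot,T)\|_{L^p},\|v(\cdot,T)\|_{L^p}\}\geq\epsilon^{-1}.
\end{equation}
\end{thm}

\begin{cor}\label{cor-main}
Assume that $\beta\neq0$ and $\alpha+\beta\neq0$, and let $m\geq1$ be an integer.
\begin{itemize}
\item[(a)] Every solitary wave is orbitally unstable in $H^s(\R)$ for every $s>0$. More precisely,
there are solutions that start arbitrarily close to it in $H^m$ and reach an arbitrarily large
$H^s$ distance from $\mathcal O$. The same is true for the zero solution.
\item[(b)] For all data in a dense $G_\delta$ subset of $H^m(\R)$, we have
$$
\limsup_{t\to+\infty}\|u(\cdot,t)\|_{L^p}=\limsup_{t\to+\infty}\|u(\cdot,t)\|_{H^s}=\infty
\qquad\text{for all } p>2 \text{ and } s>0.
$$
\end{itemize}
\end{cor}

These statements should be compared with what is known for $\beta=0$. Pelinovsky and Shimabukuro \cite{PS}
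used a higher conserved quantity to prove $H^1$ orbital stability of the MTM solitons with frequencies near
zero, as well as a global $H^1$ bound for solutions of small charge. Contreras, Pelinovsky, and
Shimabukuro \cite{CPS} obtained $L^2$ orbital stability from a B\"acklund transformation. Soliton
resolution for generic localized data is due to Saalmann \cite{Saal} and to He, Liu, and Qu \cite{HLQ}.
Together with \cite{PS}, Corollary \ref{cor-main} characterizes the integrable case:
\emph{among the systems \eqref{NLD} with $\alpha+\beta\neq0$, the MTM is the only one that has an
$H^1$ orbitally stable solitary wave.}

For the Gross--Neveu model, the earlier evidence points towards stability. It includes the simulations of
Alvarez and Carreras \cite{AC} and the Evans function computations of Berkolaiko and Comech \cite{BC}.
Recently, Boussa\"{\i}d, Comech, L\"uhrmann, and McNulty \cite{BCLM} proved that the linearization at a small
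solitary wave has no eigenvalues other than those due to symmetries, and no non-$L^2$ virtual levels. For
nonlinearities of higher order, asymptotic stability holds under spectral and symmetry
conditions \cite{CPhS}. Corollary \ref{cor-main} shows that no spectral information can yield
orbital stability for the cubic model in the energy space $H^{1/2}$ or in $H^1$.

Theorem \ref{thm-main} appears to be new even for $(u_*,v_*)=0$. Small localized solutions of cubic
Dirac equations decay \cite{CL,Pel}. For small non-localized data and Schr\"odinger dispersion,
Ifrim and Tataru proved global bounds in the defocusing case \cite{IT1} and long-time bounds
in the focusing case \cite{IT2}. In the known growth of small solutions on tori \cite{CKSTT}, waves
cannot escape. Here the growth takes place on the line, in spite of dispersion.

The mechanism goes back to Bondi \cite{Bondi}: a positive mass and a negative mass can accelerate together
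without any external force. This effect has been observed in optics \cite{Wim} and studied
for coupled Schr\"odinger solitons by formal and numerical methods \cite{SM}. In our solutions the positive
mass is a small soliton, and the negative mass is a long wave from the lower branch of the spectrum.
The soliton reflects this wave almost perfectly, unless the linearized problem has a resonance at the lower
threshold. We show that the resonance persists only for the MTM. For the Gross--Neveu model, its absence is
one of the results of \cite{BCLM}. We give an independent proof of the quantitative version needed here for all couplings.

The accelerated solutions are periodic, up to a phase, in the time of the accelerated frame.
We can therefore use space as the evolution variable, following Kirchg\"assner \cite{Kir} and the construction of
pulses with small tails by Groves and Schneider \cite{GS}. Since the solutions are exact, their stability
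never has to be studied. The use of Baire's theorem to pass from instability to unbounded orbits is
familiar from the work of Hani \cite{Hani}.

We note the limits of the result. The perturbations have small charge and are placed far from the core of the solitary wave.
Thus, Theorem \ref{thm-main} is compatible with asymptotic stability under perturbations that are small in
weighted norms, and it leaves open the case $s=0$. We also give no upper bound on $T$.

Section 2 presents the Rindler transformation, states the existence result for accelerated
solutions, and describes the steps of its proof. Section 3 studies reflection by a small soliton.
Section 4 constructs the accelerated solutions. Theorem \ref{thm-main} and Corollary \ref{cor-main} are
proved in Section 5.

\section{Rindler transformation for the cubic Dirac system}

The map $(u,v)\mapsto(\bar u,-\bar v)$ reverses the signs of $\alpha$ and $\beta$. After a rescaling
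of $(u,v)$, we may therefore assume that
$$
\alpha=2+g,\qquad \beta=-g,\qquad g\neq0,
$$
and we set $b=1+g$. The Gross--Neveu model is $g=-1$. In the variables
\begin{equation}\label{psi}
\psi_1=(u-v)/\sqrt2,\qquad \psi_2=-i(u+v)/\sqrt2,
\end{equation}
system \eqref{NLD} becomes
$$
i\psi_t=J\psi_x+\sigma_3\psi-\cN(\psi),\qquad \cN(\psi)=S\sigma_3\psi+bP\sigma_1\psi .
$$
Here $\sigma_j$ are the Pauli matrices, $J=i\sigma_2$, $S=\psi^*\sigma_3\psi$, $P=\psi^*\sigma_1\psi$, and
$W=\frac12(S^2+bP^2)$. For $\mu\in\R$ and $f\in\R^2$, define
$$
A(\mu)=-J(\mu-\sigma_3)=\begin{bmatrix}0&-1-\mu\\ \mu-1&0\end{bmatrix},\qquad
h(\mu,f)=(\mu-1)f_1^2+(\mu+1)f_2^2 .
$$

A real profile $\phi$ of a solitary wave solves $\phi'=A(\omega)\phi-J\cN(\phi)$ on the level
$h(\omega,\phi)+W(\phi)=0$. Writing $\phi=|\phi|(\cos\frac\theta2,\sin\frac\theta2)$, we find
$\theta'=2(\cos\theta-\omega)$. For small $\kappa>0$ and $\omega=\sqrt{1-\kappa^2}$, this gives the soliton
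\begin{equation}\label{soliton}
\tan\frac\theta2=\frac{\kappa}{1+\omega}\tanh\kappa x,\qquad
|\phi|^2=\frac{2(\cos\theta-\omega)}{1+g\sin^2\theta}.
\end{equation}
Put $y=\kappa x$ and $\chi=\tanh y$. We write $O_j$ for a function such that it and each of its
$y$-derivatives is $O(\kappa^je^{-2|y|})$. It follows from \eqref{soliton} that
\begin{equation}\label{expansion}
\begin{gathered}
\phi_1^2=\kappa^2\sech^2y\,\big[1+\kappa^2\big(\tfrac14-(\tfrac12+g)\chi^2\big)\big]+O_6,\\
\phi_1\phi_2=\tfrac12\kappa^3\chi\sech^2y+O_5,\qquad \phi_2^2=\tfrac14\kappa^4\chi^2\sech^2y+O_6 .
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{mass}
\int_\R\big(\omega|\phi|^2+W(\phi)\big)dx=2\kappa+O(\kappa^3).
\end{equation}

For an acceleration $a>0$, introduce the Rindler coordinates $(z,\tau)$ by
\begin{equation}\label{rindler}
x=a^{-1}R\cosh a\tau,\qquad t=a^{-1}R\sinh a\tau,\qquad R=1+az>0 .
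\end{equation}
Given a small $k>0$, define the frequencies
$$
E=-\sqrt{1+k^2},\qquad E_n=\omega+n(\omega-E),\quad n\in\mathbb Z .
$$
Thus, $E_0=\omega$, $E_{-1}=E$, and $|E_n|\geq\frac52$ for all other $n$.
Let $X_m$ be the space of sequences $\Psi=(\Psi_n)$, $\Psi_n\in\R^2$, with the norm
$\sum_n(1+|n|)^m|\Psi_n|$. We fix $m\geq1$ and denote this norm by $\|\Psi\|$. We write $\Psi_\perp$ for $\Psi$
with the component $\Psi_0$ replaced by zero. Define
$$
\cN_n(\Psi)=\sum_{n_1-n_2+n_3=n}\big[(\Psi_{n_2}\cdot\sigma_3\Psi_{n_1})\sigma_3\Psi_{n_3}
+b(\Psi_{n_2}\cdot\sigma_1\Psi_{n_1})\sigma_1\Psi_{n_3}\big].
$$
This cubic map comes from a bounded trilinear map on $X_m$. If all three arguments are supported at
the same index, then so is the value.

\begin{prop}\label{prop-rindler}
Let $\Psi$ be a continuous $X_m$-valued solution of
\begin{equation}\label{SD}
\Psi_n'=A(E_n/R)\Psi_n-R^{-1}J\cN_n(\Psi),\qquad n\in\mathbb Z,
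\end{equation}
on an interval of $z$. Let $(\tilde u,\tilde v)$ correspond to $\sum_n\Psi_n(z)e^{-iE_n\tau}$ by \eqref{psi}. Then
\begin{equation}\label{lab}
u=e^{a\tau/2}R^{-1/2}\tilde u,\qquad v=e^{-a\tau/2}R^{-1/2}\tilde v
\end{equation}
is a $C^1$ solution of \eqref{NLD}. Moreover, with $\mathcal W(\Psi)=\frac12\sum_n\Psi_n\cdot\cN_n(\Psi)$, we have
\begin{equation}\label{ham}
\cH:=\sum_nh(E_n/R,\Psi_n)+\frac{\mathcal W(\Psi)}{R},\qquad
\cH'=-\frac a{R^2}\Big(\sum_nE_n|\Psi_n|^2+\mathcal W(\Psi)\Big).
\end{equation}
\end{prop}

\begin{proof}
Since $\partial_t\pm\partial_x=e^{\mp a\tau}(R^{-1}\partial_\tau\pm\partial_z)$, the substitution \eqref{lab}
transforms \eqref{NLD} into
$R^{-1}(i\tilde\psi_\tau+\cN(\tilde\psi))=J\tilde\psi_z+\sigma_3\tilde\psi$. Equations \eqref{SD} are the
coefficients of $e^{-iE_n\tau}$ in this equation. They have the Hamiltonian form
$J\Psi_n'=\frac12\nabla_{\Psi_n}\cH$, so only the explicit dependence on $z$ contributes to $\cH'$.
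\end{proof}

Every solution of $f'=A(\mu)f$ satisfies $(|f|^2)'=-4f_1f_2$, whatever the function $\mu(z)$. Hence the
linear propagator of \eqref{SD} is bounded by $e^{|z-z'|}$ on $X_m$, and it is strongly continuous in $z$, $z'$, and $\kappa$.
The initial-value problem for \eqref{SD} is therefore locally well posed, with continuous dependence on $\kappa$.

Given an integer $K\geq1$ and a small $\delta>0$, we set $\Lambda=\delta^{-K}$ and define $z_\pm$ by
$R(z_\pm)=(4\Lambda)^{\pm1}$. Theorem \ref{thm-main} will follow from the next proposition.

\begin{prop}\label{prop-main}
Let $g\neq0$ and $m,K\geq1$. For every sufficiently small $\delta$, there are $k>0$ and a sequence $a\to0$
with the following property. For each $a$ in the sequence there are $\kappa\in[\delta/2,2\delta]$,
a point $z_0$ bounded independently of $a$, and a solution of \eqref{SD} on $[z_-,z_+]$ such that
\begin{equation}\label{small}
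\sup_z\|\Psi(z)\|\leq1,\qquad \int_{z_-}^{z_+}(1+R^{-1})^{2m+1}\|\Psi(z)\|^2dz\leq C\delta,
\end{equation}
where $C$ depends only on $g$ and $m$, and
\begin{equation}\label{core}
\sup_{|z-z_0|\leq1}\big(|\Psi_0(z)-\phi(z-z_0)|+\|\Psi_\perp(z)\|\big)\to0\quad\text{as }a\to0 .
\end{equation}
\end{prop}

The solution contains a soliton that moves along the hyperbola $z=z_0$. By \eqref{lab}, its amplitude grows
like $e^{a\tau/2}$. In the accelerated frame, $a$ acts as gravity directed to the left. The proof has three steps.

\medskip
\emph{Step 1: Reflection.} We show that a small soliton is an almost perfect mirror for waves of
frequency $E$ close to $-1$ that arrive from the right.

\medskip
\emph{Step 2: A trapped wave.} The local frequency $E/R$ enters the spectral gap at $R=|E|$. A wave of
amplitude $O(\sqrt a)$ can thus be trapped between this point and the mirror. We construct such a wave with
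the negative mass $-2\delta$ and attach the soliton to it.

\medskip
\emph{Step 3: Balance of masses.} We construct a very small solution to the left of the soliton.
The two pieces match up to one real number. By \eqref{mass} and \eqref{ham}, its sign is governed by the
total mass $2\kappa-2\delta$, so it vanishes for some $\kappa$.

\section{From a small soliton to a reflecting barrier}

Set $a=0$ in \eqref{SD} and linearize at $\Psi_0=\phi$, $\Psi_\perp=0$. The modes $n$ and $-n$ are coupled
in pairs. For $(\xi,\zeta)=(\Psi_{-1},\Psi_1)$ we obtain
\begin{equation}\label{lin}
\xi'=A(E)\xi-J(\cU\xi+\cV\zeta),\qquad \zeta'=A(E_1)\zeta-J(\cU\zeta+\cV\xi),
\end{equation}
where
$$
\cU=\begin{bmatrix}2\phi_1^2+g\phi_2^2&(3g+2)\phi_1\phi_2\\(3g+2)\phi_1\phi_2&g\phi_1^2+2\phi_2^2\end{bmatrix},\qquad
\cV=\begin{bmatrix}\phi_1^2+b\phi_2^2&g\phi_1\phi_2\\ g\phi_1\phi_2&b\phi_1^2+\phi_2^2\end{bmatrix}.
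$$
A solution of $f'=A(\mu)f$ with constant $\mu$ is called a \emph{free wave}. The quantity $h(\mu,f)$ is constant along it.
For $|\mu|>1$, define
$$
|f|_\mu^2=\frac{|h(\mu,f)|}{\sqrt{\mu^2-1}},\qquad \lambda(\mu)=\Big(\frac{|\mu|+1}{|\mu|-1}\Big)^{1/4},
$$
and note that
\begin{equation}\label{norms}
\lambda(\mu)^{-1}|f|\leq|f|_\mu\leq\lambda(\mu)|f|,\qquad 2|f_1f_2|\leq|f|_\mu^2 .
\end{equation}
The following lemma is the only place where the assumption $g\neq0$ is used.

\begin{lem}\label{lem-mirror}
Let $g\neq0$ and $N\geq1$. For every sufficiently small $\delta$, there is $k\in(0,\delta)$ such that \eqref{lin} has
a solution $(\xi,\zeta)$, depending continuously on $\kappa\in[\delta/2,2\delta]$, that converges
exponentially to free waves $(\xi^\pm,\zeta^\pm)$ as $x\to\pm\infty$, with
\begin{equation}\label{mirror}
\zeta^+=0,\qquad h(E,\xi^+)=-2\delta,\qquad
\lambda(E)^{1/2}|\xi^-|_E+\sup_x|\zeta^-|\leq\delta^N .
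\end{equation}
\end{lem}

\begin{proof}
In the first three steps we take $k=0$, so that $E=-1$ and $E_1=3+O(\kappa^2)$.

\medskip
\emph{Step 1. Decoupling.} For a matrix function $\Gamma$, put $\tilde\zeta=\zeta-\Gamma\xi$. Then
$$
\tilde\zeta'=\big(A(E_1)-J\cU+\Gamma J\cV\big)\tilde\zeta+\mathcal R(\Gamma)\xi,
$$
where
$$
\mathcal R(\Gamma)=\mathcal S\Gamma-J\cV-[J\cU,\Gamma]+\Gamma J\cV\Gamma-\Gamma',\qquad
\mathcal S\Gamma=A(E_1)\Gamma-\Gamma A(-1).
$$
The map $\mathcal S$ is uniformly invertible, because $A(-1)$ is nilpotent and the eigenvalues of $A(E_1)$ are close to
$\pm i\sqrt8$. Define $\Gamma_0=0$ and $\Gamma_{j+1}=\Gamma_j-\mathcal S^{-1}\mathcal R(\Gamma_j)$. Since
$\cU,\cV=O_2$ and $\partial_x=\kappa\partial_y$, induction gives $\mathcal R(\Gamma_j)=O_{j+2}$.
We choose $\Gamma=\Gamma_{N+3}=\mathcal S^{-1}J\cV+O_3$. The vector ${\bf e}=(0,1)^t$ satisfies $A(-1){\bf e}=0$, and therefore
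$$
\Gamma{\bf e}=-(E_1-\sigma_3)^{-1}\cV{\bf e}+O_3=-\tfrac b4\kappa^2\sech^2y\;{\bf e}+O_3 .
$$
Thus, $\cV\Gamma=O_4$ and $(\cV\Gamma)_{22}=-\frac{b^2}4\kappa^4\sech^4y+O_5$. Write $\xi=(\kappa f_1,f_2)$.
By \eqref{expansion}, system \eqref{lin} takes the form
\begin{equation}\label{scaled}
\left\{\begin{array}{l}
\partial_yf_1=-g\sech^2y\,f_2-\kappa^2(q_1f_1+q_2f_2)+O_3f+O_0\tilde\zeta,\\
\partial_yf_2=-2f_1+\kappa^2(2\sech^2y\,f_1+q_1f_2)+O_3f+O_0\tilde\zeta,\\
\partial_y\tilde\zeta=\kappa^{-1}A(E_1)\tilde\zeta+O_1\tilde\zeta+O_{N+4}f,
\end{array}\right.
\end{equation}
where
$$
q_1=\tfrac{3g+2}2\chi\sech^2y,\qquad
q_2=\big[\tfrac g4+(\tfrac12-\tfrac g2-g^2)\chi^2-\tfrac{b^2}4(1-\chi^2)\big]\sech^2y .
$$

\emph{Step 2. The threshold solution.} Impose the conditions $f\to(0,1)$ as $y\to-\infty$ and $\tilde\zeta\to0$ as
$y\to+\infty$, and let $\|f\|_\circ=\sup_y|f|/(1+|y|)$. The flow of $\kappa^{-1}A(E_1)$ is uniformly bounded, and the
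variable coefficients in \eqref{scaled} decay exponentially. The Volterra equations for $f$ from $-\infty$ and for
$\tilde\zeta$ from $+\infty$ define affine maps $\tilde\zeta\mapsto f$ and $f\mapsto\tilde\zeta$ with
$$
\|f\|_\circ\leq C(1+\|\tilde\zeta\|_{L^\infty}),\qquad \|\tilde\zeta\|_{L^\infty}\leq C\kappa^{N+4}\|f\|_\circ .
$$
Their composition is a contraction for small $\kappa$. So there is a unique solution, and it satisfies
$$
\|\tilde\zeta\|_{L^\infty}\leq C\kappa^{N+4},\qquad \|f-f^0\|_\circ\leq C\kappa^2 .
$$
Here $f^0_1=-\frac12\partial_yf_2^0$, and $f_2^0$ solves $\partial_y^2f_2^0=2g\sech^2y\,f_2^0$ with $f^0(-\infty)=(0,1)$.

\medskip
\emph{Step 3. Absence of a resonance.} We claim that, for some $c>0$ and all small $\kappa$,
\begin{equation}\label{slope}
|f_1(+\infty)|\geq c\kappa^2 .
\end{equation}
This is clear if $f_1^0(+\infty)\neq0$. Otherwise $f_2^0$ is bounded. In the variable $\chi$, it solves
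the Legendre equation $((1-\chi^2)\cP')'=2g\cP$. Therefore, $-2g=j(j+1)$ for an integer $j\geq1$, and
$f_2^0=\pm\cP(\chi)$ is the Legendre polynomial of degree $j$. Integrating the derivative of $f_1f_2^0-f_2f_1^0$, we get
$$
f_1(+\infty)f_2^0(+\infty)=-\kappa^2I+O(\kappa^3),
$$
where
$$
I=\int_\R\big[q_2(f_2^0)^2+2q_1f_1^0f_2^0+2\sech^2y\,(f_1^0)^2\big]dy .
$$
Let $I_0$ and $I_2$ be the integrals of $\cP^2$ and $\chi^2\cP^2$ over $(-1,1)$. The three-term recurrence for the
Legendre polynomials and integration by parts give
$$
I_2=\frac{4g+1}{8g+3}I_0,\qquad \int_{-1}^1\chi(1-\chi^2)\cP\cP'd\chi=-\tfrac12(I_0-3I_2),
$$
$$
\int_{-1}^1(1-\chi^2)^2(\cP')^2d\chi=-2g(I_0-I_2)-(I_0-3I_2).
$$
Since $d\chi=\sech^2y\,dy$ and $f_1^0=\mp\frac12(1-\chi^2)\cP'$, we obtain
$$
I=-\frac{(1+g)^2}4I_0+\frac{3-5g-3g^2}4I_2=-\frac{g\,(20g^2+42g+7)}{4(8g+3)}\,I_0 .
$$
Now $g=-j(j+1)/2$ is a nonzero integer, so $20g^2+42g+7$ is odd. Hence $I\neq0$, and \eqref{slope} follows.
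For the Gross--Neveu model, $I=\frac12$. For the MTM, the same formula gives $I=0$.

\medskip
\emph{Step 4. Small $k>0$.} Divide the threshold solution by $\kappa f_1(+\infty)$. Its asymptotic free waves then satisfy
$$
\xi_1^+=1,\qquad \zeta^+=0,\qquad \xi_1^-=0,\qquad \sup_x|\zeta^-|\leq C\kappa^{N+1}\leq\tfrac12\delta^N .
$$
For $E\leq-1$, the matrices $e^{xA(E)}$, $e^{xA(E_1)}$ and their derivatives in $E$ and $\omega$ grow at most polynomially in $x$.
By variation of constants, the linear map
$(\xi^+,\zeta^+)(0)\mapsto(\xi^-,\zeta^-)(0)$ is continuous in $\kappa$ and Lipschitz in $E$ up to $E=-1$.
At $E=-1$ and $\zeta^+=0$, the map $\xi^+(0)\mapsto\xi^-(0)$ is invertible by the uniqueness in Step 2. So the normalized
threshold solution is continuous in $\kappa$.

For $k>0$, take the solution of \eqref{lin} with the same values $(\xi^+,\zeta^+)(0)$. With constants that depend on $\delta$, we have
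$\xi_1^-(0)=O(k^2)$, $\xi_2^-(0)=O(1)$, and $h(E,\xi^+)=-2+O(k^2)$. Consequently,
$|\xi^-|_E^2=O(k)$, whereas $\lambda(E)=O(k^{-1/2})$. We fix $k$ sufficiently small and multiply the solution by the factor
$\sqrt{2\delta/|h(E,\xi^+)|}<1$. This yields \eqref{mirror}.
\end{proof}

\section{From a trapped wave to an accelerated soliton}

In this section we prove Proposition \ref{prop-main}. Choose $N$ with $2N\geq(2m+1)K+1$ and put $\eta=\delta^N$, so that
\begin{equation}\label{eta}
\Lambda^{2m+1}\eta^2\leq\delta .
\end{equation}
We fix $\delta$ small and take $k$ from Lemma \ref{lem-mirror}. A further small parameter $r$ is chosen next, and
$a$ is chosen last. Constants $C$ depend only on $g$ and $m$. Constants $C_*$ may also depend on $\delta$, $k$, $K$, and $N$,
but not on $\kappa$, $r$, or $a$. The symbol $o(1)$ refers to $a\to0$ and is uniform in $\kappa\in[\delta/2,2\delta]$.

We begin with the trapped wave, which is a solution of \eqref{SD} supported at $n=-1$.

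\begin{lem}\label{lem-cloud}
For small $a$, the equation $B'=A(E/R)B-R^{-1}J\cN(B)$ has a real solution on $[0,z_+]$ such that
$\cH_B=h(E/R,B)+R^{-1}W(B)$ satisfies $\cH_B(0)=-2\delta a$, and
\begin{equation}\label{cloud}
\sup_z|B|\leq C_*a^{1/4},\qquad \sup_{R\leq(1+|E|)/2}|B|\leq C_*a^{1/2},\qquad \int_0^{z_+}|B|^2dz\leq C\delta .
\end{equation}
\end{lem}

\begin{proof}
With $\mu=E/R$, $S=B_1^2-B_2^2$, and $P=2B_1B_2$, the equation gives
\begin{gather}
\cH_B'=aR^{-2}\big(|E||B|^2-W(B)\big),\qquad (|B|^2)'=-2P(1+gS/R),\label{id1}\\
\tfrac12P'=(\mu-1)B_1^2-(\mu+1)B_2^2+R^{-1}(B_1^4-B_2^4).\label{id2}
\end{gather}
Fix $\varepsilon_0\in(0,\frac12)$ so that $|B|\leq\varepsilon_0$ implies $|gS|\leq\frac12$ and $|W(B)|\leq\frac14(|E|-1)|B|^2$.
Call $c\geq0$ admissible if the solution with $B(z_+)=(c,0)$ exists on $[0,z_+]$ and satisfies $|B|\leq\varepsilon_0$ and
$\cH_B(0)\geq-2\delta a$. The admissible values form a compact set containing zero.

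For an admissible $c$, the function $\cH_B$ is increasing and $\cH_B(z_+)\leq-c^2/2$. Hence
$-2\delta a\leq\cH_B\leq0$ and $c^2\leq4\delta a$. For $R\leq(1+|E|)/2$ we have
$-\cH_B\geq\frac1{12}(|E|-1)|B|^2$, which gives the second bound in \eqref{cloud}.
At an interior positive maximum of $|B|$, \eqref{id1} implies $P=0$ and $P'\geq0$. By \eqref{id2}, this forces $B_1=0$ and
$-(\mu+1)\geq B_2^2/R$. Then $R\leq|E|$ and
$$
-2\delta a\leq\cH_B=(\mu+1)B_2^2+\frac{B_2^4}{2R}\leq-\frac{B_2^4}{2R}.
$$
This proves the first bound in \eqref{cloud}. In particular, $\sup|B|<\varepsilon_0$ for small $a$, so the largest admissible $c$
satisfies $\cH_B(0)=-2\delta a$.

Finally, \eqref{id1} gives $\int R^{-2}|B|^2dz\leq4\delta$. For $R\geq4$, \eqref{id2} gives $-P'\geq\frac12|B|^2$, so the
integral of $|B|^2$ over this region is $O(\sup|B|^2)=o(1)$. The last bound in \eqref{cloud} follows.
\end{proof}

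We restrict $a$ to a sequence along which $a^{-1/2}B(0)$ converges. Then $a^{-1/2}B$ converges locally uniformly to a free
wave $B^0$ with $h(E,B^0)=-2\delta$. This level set is a single periodic orbit. By \eqref{mirror}, there is a continuous
function $z_0=z_0(\kappa)$, independent of $a$, such that
\begin{equation}\label{phase}
\xi^+(z-z_0)=B^0(z).
\end{equation}
For small $r>0$, define $L=L(\kappa)>0$ by $\phi_1(\pm L)=r$, and put $L_\pm=z_0\pm L$. Then $L_\pm\to\pm\infty$ as $r\to0$,
uniformly in $\kappa$.

The linear estimates use the following weights. For $z\geq0$, let
$$
\nu(z)=\sqrt{1-(1-\delta^2/16)R^{-2}}\geq\frac\delta4,\qquad \rho(z)=\exp\Big(-\int_{L_+}^z\nu\Big).
$$
Since $\kappa\geq\delta/2$, there is $\gamma_*=1/C_*$ such that
\begin{equation}\label{gap}
\sqrt{1-R^{-2}}+2\gamma_*\leq\nu\leq\sqrt{1-\omega^2R^{-2}}-\gamma_*\quad\text{on }[0,z_+].
\end{equation}
For $z\leq0$, let
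$$
\vartheta(z)=e^{\delta(z-L_-)/16},\qquad \ell(z)=\lambda(E/R)^{1/2}.
$$
The function $\ell$ is increasing, and
\begin{equation}\label{ell}
1\leq\ell\leq\min\{C_*,\,C(1-R)^{-1/8}\},\qquad \lambda(E_n/R)\leq\ell^2\quad(n\neq0).
\end{equation}
The next two lemmas treat the modes $n\neq0$ and $n=0$, respectively.

\begin{lem}\label{lem-perp}
Let $U_n(z,z')$ be the propagator of $f'=A(E_n/R)f$. For small $a$ and all $n\neq0$,
\begin{align}
|U_n(z,z')|&\leq C_*\exp\int_z^{z'}(\nu-\gamma_*),&&0\leq z\leq z'\leq z_+,\label{Uright}\\
|U_n(z,z')f|_{E_n/R(z)}&\leq2|f|_{E_n/R(z')},&&z_-\leq z\leq z'\leq0.\label{Uleft}
\end{align}
\end{lem}

\begin{proof}
Put $\mu=E_n/R$. For $z\geq0$ and $\varepsilon\in(0,1)$, let $Y^2=w_1f_1^2+w_2f_2^2$, where
$w_1=|1-\mu|+\varepsilon$ and $w_2=|1+\mu|+\varepsilon$. Along a solution,
$$
(Y^2)'=2f_1f_2\big[(\mu-1)w_2-(1+\mu)w_1\big]+O(a/\varepsilon)Y^2 .
$$
The bracket is at most $2w_1w_2$ in modulus if $|\mu|\leq1$, and it equals $-2\varepsilon$ otherwise. Since
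$2|f_1f_2|\leq Y^2/\sqrt{w_1w_2}$ and $|E_n|\geq1$, we get
$$
|Y'|\leq\big(\sqrt{1-R^{-2}}+2\sqrt\varepsilon+Ca/\varepsilon\big)Y .
$$
Choose $4\sqrt\varepsilon\leq\gamma_*$. Then $Y^2$ is comparable to $(1+|\mu|)|f|^2$, and $|\mu|$ decreases with $z$. So
\eqref{gap} gives \eqref{Uright}.

For $z\leq0$, a direct computation gives
$$
(|f|_\mu^2)'=-\varsigma\,(f_1f_2)',\qquad \varsigma=\frac{a|E_n|R}{(E_n^2-R^2)^{3/2}} .
$$
The function $\varsigma$ is increasing and $\varsigma\leq C_*a$, uniformly in $n$. By \eqref{norms}, the quantity
$Z=|f|_\mu^2+\varsigma f_1f_2$ equals $(1+o(1))|f|_\mu^2$ and satisfies $|Z'|\leq\varsigma'Z$. This proves \eqref{Uleft}.
\end{proof}

\begin{lem}\label{lem-zero}
Let $a$ be small and $c\in\R$, and consider the equation $f'=A(\omega/R)f+F$ with continuous $F$.
\begin{itemize}
\item[(i)] On $[L_+,z_+]$, there is a unique solution with $f_1(L_+)=c$ and $f_1(z_+)=f_2(z_+)$.
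If $|F|\leq M\rho$, then $|f|\leq C_*(|c|+M)\rho$.
\item[(ii)] Define $z_*<0$ by $R(z_*)=\omega$. On $[z_-,L_-]$, there is a unique solution with $f_1(L_-)=c$ and $f_2(z_*)=0$.
If $|F|\leq M_1\vartheta+M_2\ell^3$, then
\begin{equation}\label{zero-left}
|f|\leq(2|c|+C_*M_1)\vartheta+C_*(|c|+M_1)a+\big(C_*a^{-2/3}+Ca^{-1}\big)M_2 .
\end{equation}
Moreover, if $c\geq0$, then $f_2(L_-)\leq-\frac\delta8c+C_*(M_1+a^{-1/3}M_2)$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\mu=\omega/R$. For $z\geq z_*$, the function $w_*=\sqrt{(1-\mu)/(1+\mu)}$ is increasing and less than one.

(i) Solve $w'=(1+\mu)w^2-(1-\mu)$ to the left from $w(z_+)=1$. By comparison, $w_*\leq w\leq1$. Hence
$\gamma:=(1+\mu)w\geq\sqrt{1-\mu^2}\geq\nu+\gamma_*$. For $d=f_2-wf_1$, we have
$$
d'=\gamma d+F_2-wF_1,\qquad f_1'=-\gamma f_1-(1+\mu)d+F_1 .
$$
Integration of the first equation from $d(z_+)=0$ gives $|d|\leq C_*M\rho$. Integration of the second from $L_+$ gives the claim.

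(ii) On $[z_*,0]$, solve $w'=(1-\mu)-(1+\mu)w^2$ with $w(z_*)=0$. Then $0\leq w\leq w_*$, $w$ is nondecreasing, and
$w'\geq a(z-z_*)-2w^2$. It follows that
\begin{equation}\label{wlow}
w\geq\tfrac14a^{1/3}\ \text{ for }z\geq z_*+a^{-1/3},\qquad w\geq\tfrac18\delta\ \text{ for }z\geq\tfrac12z_* .
\end{equation}
Indeed, if the first bound failed at $z_*+a^{-1/3}$, then integration would give $w\geq(\frac12-\frac18)a^{1/3}$ there, a contradiction.
For the second bound, note that $1-\mu\geq\delta^2/17$ for $z\geq\frac12z_*-a^{-1/2}$. In this region
$w'\geq(\frac1{17}-\frac1{32})\delta^2$ as long as $w\leq\delta/8$.

With $\gamma=(1+\mu)w$ and $d=f_2+wf_1$, we now have
$$
d'=-\gamma d+F_2+wF_1,\quad d(z_*)=0,\qquad f_1'=\gamma f_1-(1+\mu)d+F_1,\quad f_1(L_-)=c .
$$
By the first bound in \eqref{wlow}, the kernel $\exp(-|\int_z^{z'}\gamma|)$ has integral at most $Ca^{-1/3}$ in $z'$. Therefore,
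$$
|d|\leq C_*(M_1\vartheta+a^{-1/3}M_2).
$$
This estimate and the second bound in \eqref{wlow} give the assertion about $f_2(L_-)=d(L_-)-w(L_-)c$.
Next we integrate the equation for $f_1$ to the left. For $z\geq z_*/2$ we have $\gamma\geq\delta/8$, which is twice the rate of
$\vartheta$. For $z\leq z_*/2$, the weight $\vartheta$ is exponentially small in $1/a$. Thus,
$$
|f_1|\leq(|c|+C_*M_1)\vartheta+C_*(|c|+M_1)a^2+C_*a^{-2/3}M_2\quad\text{on }[z_*,L_-].
$$

On $[z_-,z_*)$, put $Y^2=f_1^2+\frac{\omega+R}{\omega-R}f_2^2$. Since $f_2(z_*)=0$, we have $Y\to|f_1(z_*)|$ as $z\to z_*$.
The coefficient of $f_2^2$ increases with $z$, so $-Y'\leq2(\omega-R)^{-1/2}|F|$. By \eqref{ell},
$$
\int_{z_-}^{z_*}(\omega-R)^{-1/2}\ell^3dz\leq\frac Ca\int_0^\omega(\omega-R)^{-7/8}dR\leq\frac Ca .
$$
The contribution of $M_1\vartheta$ is exponentially small. Since $|f|\leq Y$, bound \eqref{zero-left} follows.
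\end{proof}

We now attach the soliton to the trapped wave. Let ${\bf B}\in X_m$ have the single nonzero component ${\bf B}_{-1}=B$.
Let $\Xi\in X_m$ have the components $\Xi_{-1}=\xi$ and $\Xi_1=\zeta$ from Lemma \ref{lem-mirror}, and zero otherwise.

\begin{lem}\label{lem-right}
For small $r$ and $a$, system \eqref{SD} has a solution $\Psi^+$ on $[L_-,z_+]$ such that $\Psi^+(L_-)$ is continuous in $\kappa$ and
$\|\Psi^+-{\bf B}\|\leq C_*r\rho$ on $[L_+,z_+]$. Locally uniformly in $z\geq L_-$,
\begin{equation}\label{limit}
\Psi_0^+(z)=\phi(z-z_0)+o(1),\qquad a^{-1/2}\Psi^+_\perp(z)=\Xi(z-z_0)+o(1)\ \text{ in }X_m .
\end{equation}
The value $\cH^+$ of $\cH$ on $\Psi^+$ at $z=L_-$ satisfies
\begin{equation}\label{Hplus}
|a^{-1}\cH^+-2(\kappa-\delta)|\leq C\delta^3+C_*r^2+o(1).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1. Construction.} In this step the norm is that of $X_{m+1}$. On $[L_+,z_+]$, write $\Psi^+={\bf B}+\Phi$ and impose
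$$
\Phi_\perp(z_+)=0,\qquad \Phi_{0,1}(L_+)=r,\qquad \Phi_{0,1}(z_+)=\Phi_{0,2}(z_+).
$$
By \eqref{Uright} and Lemma \ref{lem-zero}(i), the linear problem has a solution operator bounded by $C_*$ in the norm
$\sup_z\|\Phi\|/\rho$. On a ball of radius $C_*r$, the map $\Phi\mapsto\cN({\bf B}+\Phi)-\cN({\bf B})$ has Lipschitz constant at most
$C_*(r^2+a^{1/2})$, by \eqref{cloud}. Hence there is a unique solution with $\|\Phi\|\leq C_*r\rho$.

For fixed $a$, this solution is determined by the number $\Phi_{0,1}(z_+)$ through the initial-value problem at $z_+$.
If $\kappa_j\to\kappa$, then every limit point of these numbers gives a solution for $\kappa$ with the same boundary conditions
in the same closed ball. Uniqueness therefore implies continuity in $\kappa$.

The terms that are cubic in $\Phi_0$ do not contribute to the modes $n\neq0$. So the source in the equation for $\Phi_\perp$ is bounded by
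$$
C\big(\|\Phi\|^2\|\Phi_\perp\|+|B|\|\Phi\|^2+|B|^2\|\Phi\|\big).
$$
The weight $\rho$ is exponentially small in $1/a$ for $R\geq(1+|E|)/2$. Thus \eqref{cloud} gives $|B|\rho+|B|^2\leq C_*a^{1/2}$, and
\eqref{Uright} yields
\begin{equation}\label{Phiperp}
\|\Phi_\perp\|\leq C_*a^{1/2}\rho .
\end{equation}

\emph{Step 2. The limit $a\to0$.} It suffices to consider sequences along which $\kappa$ converges. After passing to a subsequence,
$\Psi_0^+$ converges locally uniformly for $z\geq L_+$ to a decaying solution $f$ of $f'=A(\omega)f-J\cN(f)$ with $f_1(L_+)=r$ and
$|f|\leq C_*r$. The local stable manifold of zero is a graph over $f_1$, so $f=\phi(\cdot-z_0)$.

We continue $\Psi^+$ to $[L_-,L_+]$ by the initial-value problem. The subspace $\Psi_\perp=0$ is invariant. Hence Gronwall's inequality
shows that $\Psi_0^+-\phi(\cdot-z_0)=o(1)$ and $\Psi_\perp^+=O(a^{1/2})$ in $X_{m+1}$ on this interval.

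The embedding $X_{m+1}\subset X_m$ is compact. By the Arzel\`a--Ascoli theorem, a subsequence of $a^{-1/2}\Psi_\perp^+$ converges locally uniformly in $X_m$.
The limit solves the system linearized at $\phi(\cdot-z_0)$. By \eqref{Phiperp}, its component $n=-1$ converges exponentially to $B^0$ as
$z\to+\infty$, and its other components converge exponentially to zero. For each pair $(n,-n)$, the free waves are bounded and the potentials are integrable, so
such a solution is unique. By \eqref{phase}, the limit is $\Xi(\cdot-z_0)$. This proves \eqref{limit}.

\medskip
\emph{Step 3. The Hamiltonian.} Integrate \eqref{ham} for $\Psi^+$ over $[L_-,z_+]$ and for ${\bf B}$ over $[0,z_+]$, and subtract.
The values of $\cH$ at $z_+$ differ by $o(a)$. On $[L_+,z_+]$ the integrands differ by at most $C_*a\rho$. Dominated convergence
and $\cH_B(0)=-2\delta a$ give
$$
a^{-1}\cH^+=-2\delta+\int_{-L}^\infty\big(\omega|\phi|^2+W(\phi)\big)dx+o(1).
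$$
The integral over $(-\infty,-L)$ is at most $C_*r^2$, so \eqref{Hplus} follows from \eqref{mass}.
\end{proof}

The next lemma constructs the solution to the left of the soliton, where only the small transmitted waves remain.

\begin{lem}\label{lem-left}
For small $r$ and $a$, system \eqref{SD} has a solution $\Psi^-$ on $[z_-,L_-]$ such that $\Psi^-(L_-)$ is continuous in $\kappa$ and agrees with
$\Psi^+(L_-)$ in all entries except possibly $\Psi_{0,2}$. It satisfies
\begin{equation}\label{left}
\|\Psi^-\|\leq C(r\vartheta+\eta a^{1/2}\ell),\qquad \Psi^-_{0,2}(L_-)\leq-\frac{\delta r}{10} .
\end{equation}
The value $\cH^-$ of $\cH$ on $\Psi^-$ at $z=L_-$ satisfies
\begin{equation}\label{Hminus}
a^{-1}|\cH^-|\leq C\eta^2+C_*r^2 .
\end{equation}
\end{lem}

\begin{proof}
We prescribe $\Psi_\perp(L_-)=\Psi_\perp^+(L_-)$, $\Psi_{0,1}(L_-)=\Psi^+_{0,1}(L_-)=r+o(1)$, and $\Psi_{0,2}(z_*)=0$. Define
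$$
G=r\vartheta+\eta a^{1/2},\qquad H=\eta a^{1/2}\ell,\qquad
|||\Psi|||=\sup_z\frac{|\Psi_0|}G+\sup_z\frac{\|\Psi_\perp\|}H .
$$
By Lemma \ref{lem-zero}(ii) and Duhamel's formula, the problem takes the form $\Psi=\Psi^{\rm lin}+\mathcal T(\Psi,\Psi,\Psi)$, where
$\Psi^{\rm lin}$ solves the linear equation with these data and $\mathcal T$ is trilinear.

If $r$ is small, then $(\xi,\zeta)(-L)$ is as close as we wish to $(\xi^-,\zeta^-)(-L)$. Hence \eqref{mirror} and \eqref{limit} imply that, at $z=L_-$,
$$
\ell\,|\Psi^+_{-1}|_{E/R}+\sum_{n\neq0,-1}(1+|n|)^m|\Psi_n^+|\leq C\eta a^{1/2}.
$$
We apply \eqref{Uleft} and \eqref{norms}. For $n=-1$ we use $\ell(z)^2\leq\ell(z)\ell(L_-)$, and for the other $n\neq0$ we use $\lambda(E_n/R)\leq2$.
Together with \eqref{zero-left}, this gives $|||\Psi^{\rm lin}|||\leq C$.

Now let the three arguments of $\mathcal T$ have norm at most one. The source in the modes $n\neq0$ is bounded by $C\Lambda(G+H)^2H$.
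By \eqref{Uleft} and \eqref{ell}, we have $|U_n(z,z')|\leq2\ell(z)\ell(z')^3$ for $z\leq z'$. Therefore,
\begin{align*}
\frac{\|\mathcal T_\perp\|}H\leq C\Lambda\int_{z_-}^{L_-}\ell^4(G+H)^2dz
&\leq C_*r^2+C\Lambda\eta^2\int_0^1(1-R)^{-3/4}dR\\
&\leq C_*r^2+C\Lambda\eta^2 .
\end{align*}
The source in the mode $n=0$ is bounded by $C\Lambda(G+H)^3$. So Lemma \ref{lem-zero}(ii) applies with $c=0$, $M_1=C\Lambda r^3$, and
$M_2=C\Lambda\eta^3a^{3/2}$, and gives
$$
|\mathcal T_0|/G\leq C_*r^2+C\Lambda\eta^2+o(1).
$$
By \eqref{eta}, the norm of $\mathcal T$ is at most $C\delta+C_*r^2+o(1)$. For small $\delta$, $r$, and $a$, the contraction principle gives
a unique solution in a ball of radius $C$. This proves the first bound in \eqref{left}. The second follows from the last assertion of
Lemma \ref{lem-zero}(ii), since $C_*(M_1+a^{-1/3}M_2)\leq C_*r^3+o(1)$. Continuity in $\kappa$ follows as in Lemma \ref{lem-right}, because
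$\Psi^-$ is determined by the prescribed data at $L_-$ and the number $\Psi_{0,2}^-(L_-)$.

Finally, \eqref{left} and \eqref{ell} give
\begin{equation}\label{leftL2}
\int_{z_-}^{L_-}\|\Psi^-\|^2dz\leq C\eta^2+C_*r^2,
\end{equation}
and $|\cH|\leq C\eta^2a$ at the point where $R=\frac12$. Integrating \eqref{ham} from this point to $L_-$, we obtain \eqref{Hminus}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-main}]
By \eqref{Hplus} and \eqref{Hminus}, for small $\delta$, $r$, and $a$, the continuous function $\cH^+-\cH^-$ is negative at $\kappa=\delta/2$ and
positive at $\kappa=2\delta$. Choose $\kappa$ at which it vanishes.

The points $\Psi^\pm(L_-)$ can differ only in the entry $\Psi_{0,2}$. Both have norm at most $Cr$, and both satisfy $\Psi_{0,2}\leq-\delta r/10$.
For $\Psi^-$ this is \eqref{left}, and for $\Psi^+$ it follows from \eqref{limit} and \eqref{soliton}. On the segment between the two points,
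$$
\frac{\partial\cH}{\partial\Psi_{0,2}}=2\Big(1+\frac\omega R\Big)\Psi_{0,2}+O(r^3)<0 .
$$
So $\cH^+=\cH^-$ implies $\Psi^+(L_-)=\Psi^-(L_-)$. The two pieces form a solution of \eqref{SD} on $[z_-,z_+]$.

Property \eqref{core} and the bound $\|\Psi\|\leq1$ follow from Lemmas \ref{lem-cloud}, \ref{lem-right}, and \ref{lem-left}.
The intervals $[L_+,z_+]$, $[L_-,L_+]$, and $[z_-,L_-]$ contribute to the integral in \eqref{small} at most
$$
C\delta+C_*r^2,\qquad C\delta+o(1),\qquad C\Lambda^{2m+1}\eta^2+C_*r^2,
$$
by \eqref{cloud}, \eqref{limit}, and \eqref{leftL2}, respectively. In view of \eqref{eta}, the sum is at most $C\delta$ for small $r$ and $a$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}

Choose $K$ with $K(\frac12-\frac1p)\geq2$. Let $\Psi$ be given by Proposition \ref{prop-main}, and let $(u,v)$ be the corresponding solution
\eqref{lab}. It is defined wherever $(4\Lambda)^{-1}\leq R\leq4\Lambda$. Since $R^2=a^2(x^2-t^2)$, this region contains the triangle
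$$
\Delta=\big\{t\geq0,\quad a(x-t)\geq(2\Lambda)^{-1},\quad a(x+t)\leq2\Lambda\big\}.
$$

We first estimate the data. At $t=0$ we have $x=a^{-1}+z$ and $\psi=R^{-1/2}\sum_n\Psi_n(z)$. Differentiating \eqref{SD} and using
$|E_n|\leq C(1+|n|)$ and $\|\Psi\|\leq1$, we obtain by induction
$$
\|\partial_z^j\Psi\|_{X_{m-j}}\leq C(1+R^{-1})^j\|\Psi\|,\qquad 0\leq j\leq m .
$$
Multiply the data by a smooth function of $R$ with values in $[0,1]$ that equals one on $[(2\Lambda)^{-1},2\Lambda]$ and is supported in
$((4\Lambda)^{-1},4\Lambda)$. For small $a$, its first $m$ derivatives in $x$ are bounded by one. By \eqref{small}, the resulting compactly
supported data $(u^\delta,v^\delta)$ satisfy
\begin{equation}\label{data}
\|u^\delta\|_{H^m}^2+\|v^\delta\|_{H^m}^2\leq C\delta .
\end{equation}
By local uniqueness, the global solution with these data coincides with $(u,v)$ in $\Delta$.

Next, let $T=a^{-1}\sinh(\log\Lambda)$, and consider the points of the line $t=T$ with $|z-z_0|\leq1$. At these points
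$R=1+o(1)$ and $e^{a\tau}=\Lambda(1+o(1))$, so they belong to $\Delta$. Along the line we have $dx/dz=1/\cosh a\tau$. Hence these points fill an interval of
length at least $\Lambda^{-1}$. By \eqref{core} and \eqref{expansion},
$$
|\tilde u|=\frac{|\phi(z-z_0)|}{\sqrt2}+o(1)\geq\frac\delta4
$$
on this interval. Then \eqref{lab} gives $|u|\geq\frac15\delta\Lambda^{1/2}$ there, and therefore
\begin{equation}\label{growth}
\|u(\cdot,T)\|_{L^p(\Delta\cap\{t=T\})}\geq\tfrac15\delta\Lambda^{\frac12-\frac1p}\geq\frac1{5\delta}.
\end{equation}

Now approximate $(u_*,v_*)$ within $\epsilon/2$ in $H^m$ by compactly supported data. Add a translate of $(u^\delta,v^\delta)$ on the right and
its image under the symmetry $(u,v)(x)\mapsto(v,u)(-x)$ on the left. We choose the translation so large that the bases of the two copies of $\Delta$
do not meet the supports of the other terms. By Theorem \ref{thm-gwp}, the new solution satisfies \eqref{growth} for $u$ in the right triangle and for
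$v$ in the left one. For small $\delta$, bounds \eqref{data} and \eqref{growth} give \eqref{before} and \eqref{after} with strict inequalities.
By continuous dependence and the embedding $H^m\subset L^p$, we can replace the data by nearby data in $C_c^\infty(\R)$.
This proves Theorem \ref{thm-main}. \qed

\begin{proof}[Proof of Corollary \ref{cor-main}]
Given $s>0$, choose $p>2$ such that $H^s(\R)\subset L^p(\R)$.

(a) The profile $(U,V)$ solves a polynomial ordinary differential equation, so it belongs to $H^m$ for every $m$. A Lorentz boost
contracts the variable $x$ and multiplies one of the two components by a factor that is at most one. Hence
$\min\{\|u\|_{L^p},\|v\|_{L^p}\}$ is bounded on $\mathcal O$. Theorem \ref{thm-main} with $(u_*,v_*)=(U,V)$ shows that the $L^p$ distance to $\mathcal O$, and
therefore the $H^s$ distance, becomes arbitrarily large. The zero solution is treated in the same way.

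(b) For $j\geq1$, let $\mathcal G_j$ be the set of data in $H^m$ such that $\|u(\cdot,t)\|_{L^{2+1/j}}>j$ for some $t>0$. It is open by
Theorem \ref{thm-gwp} and dense by Theorem \ref{thm-main}. By Baire's theorem, $\bigcap_j\mathcal G_j$ is a dense $G_\delta$ set. For $2+1/j\leq p$,
interpolation gives $\|u\|_{L^{2+1/j}}\leq\max\{\|u\|_{L^2},\|u\|_{L^p}\}$. Since the charge is conserved, for data in this set every norm $\|u(\cdot,t)\|_{L^p}$ with $p>2$
is unbounded on $t>0$. These norms are bounded on finite time intervals, and the claim follows.
\end{proof}

\end{document}
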